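# Persistence probabilities of Gaussian fields with nonnegative covariance and of their tensor products

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a centered Gaussian field with nonnegative covariance, and let $D$ be the mean squared norm of its minimal-norm majorant in the reproducing kernel Hilbert space. We prove that $e^{-5D/2}\le P(X\le 0)\le e^{-D/2}$, with a similar estimate for every nonnegative barrier. No homogeneity or self-similarity is assumed. We then express the persistence log-probability of an arbitrary tensor product $X\otimes Y$ of such fields through its factors, up to squared logarithms. If $Y$ is homogeneous and Hölder continuous with integrable covariance, the logarithms disappear: the persistence exponent of $X\otimes Y$ has the order $-\ln P(X\le0)$, uniformly in $X$. In particular, the exit exponent of fractional Brownian motion from a cone containing its dual is comparable to minus the logarithm of the solid angle, in every dimension. Exact asymptotics of the exponents are found for a pursuit problem and for fractional Brownian sheets.

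## 1. Introduction

The *persistence probability* of a centered Gaussian field $X(t)$, $t\in G$, is the probability that $X$ stays below a given level throughout $G$. For the zero level we write
$$\Psi_X=-\ln P(X(t)\le 0,\ t\in G).$$
Li and Shao [14] bounded such probabilities from below by means of metric entropy, and from above by selecting weakly correlated points. The two bounds have the same logarithmic order for the fractional Brownian sheet, but not in general. Molchan [17] proved that persistence exponents exist for homogeneous fields with nonnegative covariance and for a class of tensor products of self-similar processes.

Two questions remain. The first is the order of $\Psi_X$ for a general field. It has been answered for broad classes of stationary processes and homogeneous fields [5–8]. For small ball probabilities, that is, for symmetric two-sided barriers, a general characterization was recently given by Mourtada [18]. The second question is how the persistence of a tensor product depends on its factors. The main case with a sharp answer is the pursuit problem [12, 13, 16].

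We treat both questions for fields with nonnegative covariance. Among the functions $\varphi\ge X$ in the reproducing kernel Hilbert space of $X$, take the one of least norm, and put $D_X=E\|\varphi\|^2$. Our main result is
$$\tfrac12D_X\le\Psi_X\le\tfrac52D_X. \tag{1.1}$$
Thus the cost of a rare event is determined, within a factor 5, by a quadratic obstacle problem for typical paths.

The left inequality is a standard consequence of Gaussian concentration, and the right one is our contribution. Geometrically, it concerns the solid angle of a convex cone that contains its dual. In $R^n$ this angle is at least $c^n$, by a result of Hall, Prymak and Sujsuntinukul [10] that Nazarov had announced for self-dual cones. In (1.1), $n$ is replaced by $D_X$, the statistical dimension [2] of the dual cone. This makes the estimate two-sided and applicable to random fields.

The results on tensor products rest on (1.1) and on the construction of deterministic barriers above which the energy of the field is exponentially small (Proposition 8).

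## 2. Results

All fields are centered and Gaussian, with positive variances. The parameter set is either countable, or a separable metric space on which the field and the barrier are continuous. The second case reduces to the first. We denote by $B$ the covariance of $X$ and by $(\mathbf H,\|\cdot\|)$ the Hilbert space with reproducing kernel $B$. Inequalities between functions are pointwise. Put
$$\operatorname{Cap}(f)=\inf\{\|\varphi\|^2:\ \varphi\in\mathbf H,\ \varphi\ge f\},$$
$$D_X(b)=E\operatorname{Cap}(X-b),\qquad \Psi_X(b)=-\ln P(X\le b).$$
The argument $b=0$ is omitted. By weak compactness of balls in $\mathbf H$, $\operatorname{Cap}(f)$ is the increasing limit of its values for the restrictions to finite subsets of $G$. The same is true of $D_X(b)$ and $\Psi_X(b)$. Estimates that are uniform over finite sets therefore hold in general.

For finite $G$ we write $X(t)=\langle g,v_t\rangle$, where $g$ has the standard Gaussian law $\gamma$ on $R^n$ and the vectors $v_t$ span $R^n$. We identify $x\in R^n$ with the function $x(t)=\langle x,v_t\rangle$, so that $\mathbf H=R^n$ and $X=g$. Let $\Pi_b$ be the metric projection onto the polyhedron $K_b=\{x:x\le b\}$, and let $V_b(x)=x-\Pi_bx$. Then
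$$\operatorname{Cap}(x-b)=\operatorname{dist}^2(x,K_b)=|V_b(x)|^2 .$$
This function of $x$ is convex, with gradient $2V_b$. The map $V_b$ is Lipschitz and piecewise affine, and $V_b(x)$ is a nonnegative combination of the $v_t$. Hence, if $B\ge0$,
$$V_b(x)\ge\max(x-b,\,0). \tag{2.1}$$

For a finite measure $\mu\ge0$ on $G$, write $\mu(X)=\int X\,d\mu$ and $B(\mu,\mu)=\iint B\,d\mu\,d\mu$. If $\varphi\ge X$, then $\mu(X)\le\|\varphi\|B(\mu,\mu)^{1/2}$. So for any *random* measure $\mu$ with $E\mu(X)>0$,
$$D_X\ge (E\mu(X))^2/EB(\mu,\mu). \tag{2.2}$$

### 2.1 Fields with nonnegative covariance

**Theorem 1.** Let $B\ge0$. Then for every barrier $b\ge0$,
$$\tfrac12D_X(b)\le\Psi_X(b)\le\tfrac52D_X(b/2). \tag{2.3}$$
Moreover, for each $s\in(0,1)$ there is a constant $C_s$, depending only on $s$, such that
$$\Psi_X(b)\le C_sD_X(sb). \tag{2.4}$$

*Remarks.* 1. Let $G$ be finite and $B$ nondegenerate, and let $N$ be the number of points at which $X$ touches its majorant $V_0(g)$. Then $D_X=EN$ (see [2]), and $\{X\le0\}=\{N=0\}$ a.s. So (1.1) is a universal law of Poisson type:
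$$e^{-5EN/2}\le P(N=0)\le e^{-EN/2}.$$

2. By convex duality, $\operatorname{Cap}(X)^{1/2}=\sup_\mu\mu(X)_+/B(\mu,\mu)^{1/2}$. This supremum has variance at most 1. If $w$ is its mean, then
$$\tfrac12w^2\le\Psi_X\le\tfrac52(w^2+1).$$
The majorizing measure theorem [20] now describes $\Psi_X$ in metric terms, up to absolute constants.

3. The constant $1/2$ is optimal (Section 4.1). Independent variables show that $5/2$ cannot be lowered below $\ln4$. Two variables with correlation near $-1$ show that the condition $B\ge0$ cannot be dropped. One variable with $b\to\infty$ shows that (2.4) fails for $s=1$.

Before the proof we state two auxiliary results. The first collects known inequalities.

**Proposition 2.** Let $K\subset R^n$ be closed and convex, with $\gamma(K)>0$, and let $\eta$ have the law of $g$ conditioned on $g\in K$.

(a) ([21]) There is a coupling of $g$ and $\eta$ with $E|g-\eta|^2\le-2\ln\gamma(K)$.

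(b) (Hargé [11]) $EF(\eta-E\eta)\le EF(g)$ for every convex function $F$.

(c) ([3]; see [17, (2.22)]) For any field $X$ and $f\in\mathbf H$, one has $\sqrt{\Psi_X}\le\sqrt{\Psi_X(f)}+\|f\|/\sqrt2$.

We also use Gaussian concentration and the inequalities of Slepian, Sudakov and Sudakov–Fernique [1]. When $B\ge0$, Slepian's lemma makes $\Psi_X(b)$ a subadditive function of the set $G$.

The second result compares two correlated copies of the field.

**Proposition 3.** Let $G$ be finite, $B\ge0$, $b\ge0$ and $K=K_b$. For an independent copy $g'$ of $g$, put
$$p(\omega)=P(g\in K,\ -g\cos\omega-g'\sin\omega\in K).$$
If $\pi/2\le\omega<\pi$, $0<\tau_0\le\omega/2$ and $0<s\le\cos^2(\tau_0/2)$, then
$$(\tau_0-\sin\tau_0\cos\tau_0)\,p'(\omega)\le D_X(sb)\,p(\omega). \tag{2.5}$$

The proof is in Section 3.

**Proof of Theorem 1.** We may assume that $G$ is finite. The point $-\sum_t v_t$ is interior to $K$, so $\gamma(K)>0$ and $p(\omega)>0$. The left inequality in (2.3) follows from Proposition 2(a), because $\operatorname{dist}(g,K)\le|g-\eta|$.

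The function $p$ is continuous on $[\pi/2,\pi]$, with $p(\pi/2)=\gamma(K)^2$ and $p(\pi)=\gamma(K)$. Therefore
$$\Psi_X(b)=\int_{\pi/2}^{\pi}\frac{p'(\omega)}{p(\omega)}\,d\omega .$$
For $s=1/2$ we may take $\tau_0=\omega/2$ in (2.5), which gives
$$\Psi_X(b)\le D_X(b/2)\int_{\pi/2}^\pi\frac{2\,d\omega}{\omega-\sin\omega}.$$
The convex function $\omega-\sin\omega$ lies above its tangent at $2\pi/3$. Hence the integral is at most
$$\frac43\ln\frac{14\pi-6\sqrt3}{5\pi-6\sqrt3}<2.46 .$$
This proves (2.3). For (2.4), fix $\tau_0\in(0,\pi/4]$ with $\cos^2(\tau_0/2)\ge s$ and integrate (2.5). ∎

### 2.2 Tensor products

Let $X$ and $Y$ be fields on $G$ and $G'$. Their tensor product $X\otimes Y$ is the field on $G\times G'$ with covariance $B_X(t,t')B_Y(r,r')$. Its Hilbert space is $\mathbf H_X\otimes\mathbf H_Y$. For a field of unit variance we write $c_X=\operatorname{Cap}(1)$ for the usual capacity of its parameter set.

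The next statement is an analogue, for persistence, of Chevet's formula [4] for the expected supremum of a tensor product.

**Theorem 4.** Let $X$ and $Y$ have unit variances and nonnegative covariances. Then, with an absolute constant $C$,
$$\tfrac1{10}\,(c_Y\Psi_X+c_X\Psi_Y)\le\Psi_{X\otimes Y}\le C\left[c_Y\Psi_X\ln^2(2+\Psi_X)+c_X\Psi_Y\ln^2(2+\Psi_Y)\right].$$

Now let $Y(\mathbf r)$, $\mathbf r\in R^d$, be a continuous homogeneous field such that

a) $B_Y\ge0$ and $B_Y(\mathbf 0)=1$;

b) $E|Y(\mathbf r)-Y(\mathbf 0)|^2\le c|\mathbf r|^{2\alpha}$ for some $\alpha>0$;

c) $\beta=\int B_Y(\mathbf r)\,d\mathbf r<\infty$.

For a field $X$ on $G$ with $B_X\ge0$, put
$$\Psi_T=-\ln P\left(X\otimes Y\le0\text{ on }G\times[0,T]^d\right),\qquad\theta(X;Y)=\lim_{T\to\infty}\Psi_T/T^d .$$
The limit exists by subadditivity, as in [17].

**Theorem 5.** Let $Y$ satisfy (a–c).

(i) There is a constant $C_Y$ such that, for every field $X$ with nonnegative covariance,
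$$\Psi_X/(5\beta)\le\theta(X;Y)\le C_Y\Psi_X .$$

(ii) Consider a sequence of such fields $X$ with $D_X<\infty$. Suppose that there are nonnegative functions $f\in\mathbf H_X$ with
$$\|f\|^2\le(1+o(1))D_X,\qquad D_X(f)=o(D_X). \tag{2.6}$$
Then $\Psi_X\sim D_X/2$ and $\theta(X;Y)\sim\Psi_X/\beta$.

Condition (2.6) says that a nonrandom majorant is asymptotically as good as the optimal one.

Let $W_h$ be the fractional Brownian motion of index $h$, and let $Y_h(r)=e^{-hr}W_h(e^r)$ be its Lamperti transform. It satisfies (a–c), and its covariance $B_h$ has the integral (see [17, Section 4])
$$\beta_h=2\Gamma(2h)\Gamma(1-h)/\Gamma(1+h).$$

**Corollary 6.** Let $\mathcal C\ne R^n$ be a closed convex cone that contains its dual $\mathcal C^*=\{v:\langle v,x\rangle\ge0,\ x\in\mathcal C\}$. Let $\mathbf W_h$ consist of $n$ independent copies of $W_h$. Then
$$P(\mathbf W_h(r)\in\mathcal C,\ 1\le r\le T)=T^{-\theta+o(1)},\qquad \frac1{5\beta_h}\le\frac{\theta}{-\ln\gamma(\mathcal C)}\le C_h,$$
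where $C_h$ depends only on $h$.

This is Theorem 5(i) for $X(v)=-\langle g,v\rangle$, $v\in\mathcal C^*\setminus\{0\}$, and $Y=Y_h$. For $h=1/2$, a lower bound of this form is due to Friedland and Hayman [9]. The upper bound is a converse to theirs, with a constant independent of the dimension.

Theorems 4 and 5 are based on Propositions 7 and 8, which are proved in Section 3.

**Proposition 7.** Let $Y$ have unit variance and $B_Y\ge0$. Let $\nu$ be a finite measure on $G'$ with $\int B_Y(r,r')\,\nu(dr')\le1$ for $\nu$-almost all $r$. Then $D_{X\otimes Y}\ge\nu(G')D_X$.

**Proposition 8.** Let $G$ be finite and $B_X\ge0$. For each integer $j\ge0$ there is a nonnegative $f_j\in\mathbf H$ with
$$\|f_j\|\le(1+j\sqrt2)\sqrt{D_X},\qquad D_X(f_j)\le2^{-j}D_X .$$

**Proof of Theorem 4.** We may assume that $G$ and $G'$ are finite. Put $Z=X\otimes Y$, and let $\chi_X,\chi_Y$ be the minimal-norm majorants of the function 1.

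*Step 1: the lower bound.* By the Kuhn–Tucker conditions, $\chi_Y=\int B_Y(\cdot,r)\,\nu(dr)$ for a measure $\nu\ge0$ supported where $\chi_Y=1$. Hence $\nu(G')=c_Y$, and Proposition 7 gives $D_Z\ge c_YD_X$. Symmetrically, $D_Z\ge c_XD_Y$. The lower bound follows from (1.1). Taking a single variable for $Y$, we also get $c_X\le2D_X$.

*Step 2: the upper bound.* Let $f=f_j$ be given by Proposition 8, where $j\ge0$ is the least integer with $2^j\ge D_X$. Then
$$\|f\|\le C\sqrt{D_X}\ln(2+D_X).$$
Since $\varphi\le\|\varphi\|$ for $\varphi\in\mathbf H_X$, we have $E\max(X-f)\le D_X(f)^{1/2}\le1$. Choose $\tilde f$ for $Y$ in the same way, and put
$$m=\max_{t,r}\,[Z(t,r)-f(t)-\tilde f(r)].$$

We have $1-B_XB_Y\le(1-B_X)+(1-B_Y)$. So the increments of $Z$ are dominated in $L_2$ by those of $X(t)+Y(r)$ with independent summands. The Sudakov–Fernique inequality for vectors with equal means [1, Theorem 2.2.3] gives $Em\le2$. Also $\operatorname{Var}m\le1$, so $Em_+^2\le9$.

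The function $f\otimes\chi_Y+\chi_X\otimes\tilde f+m_+\chi_X\otimes\chi_Y$ majorizes $Z$. Therefore
$$\sqrt{D_Z}\le\|f\|\sqrt{c_Y}+\|\tilde f\|\sqrt{c_X}+3\sqrt{c_Xc_Y}.$$
It remains to use $c_X\le2D_X$ and to apply (1.1) to $X$, $Y$ and $Z$. ∎

**Proof of Theorem 5.** Write $D=D_X$ and $Z=X\otimes Y$.

*Step 1: the lower bound.* Proposition 7 with $\nu=d\mathbf r/\beta$ on $[0,T]^d$, together with (1.1), gives
$$\theta(X;Y)\ge D/(2\beta)\ge\Psi_X/(5\beta). \tag{2.7}$$

In Steps 2 and 3 we show that for each $\varepsilon>0$ there is $C=C(Y,\varepsilon)$ such that, for all nonnegative $f\in\mathbf H_X$,
$$\sqrt{\theta(X;Y)}\le(1+\varepsilon)\frac{\|f\|}{\sqrt{2\beta}}+\varepsilon\sqrt D+C\sqrt{D_X(f)}. \tag{2.8}$$

*Step 2: a majorant on the unit cube.* Let $G$ be finite. Then $Z(\cdot,\mathbf r)$ is the vector $\mathbf Y(\mathbf r)\in R^n$ whose coordinates are independent copies of $Y$. By (2.1), a standard Gaussian vector $\eta$ and any $\phi\in R^n$ satisfy
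$$\eta\le\phi+V_0(\eta-\phi),\qquad V_0(\eta-\phi)\ge0,\qquad E|V_0(\eta-\phi)|^2=D_X(\phi). \tag{2.9}$$

Let $\pi_j\mathbf r$ be the lower corner of the dyadic cube of side $2^{-j}$ that contains $\mathbf r\in[0,1)^d$. For any $J$,
$$\mathbf Y(\mathbf r)=\mathbf Y(\pi_J\mathbf r)+\sum_{j>J}\left[\mathbf Y(\pi_j\mathbf r)-\mathbf Y(\pi_{j-1}\mathbf r)\right].$$
As $\mathbf r$ varies, the first term runs through $2^{Jd}$ standard Gaussian vectors. We apply (2.9) to them with $\phi=f$. The $j$th increment runs through at most $2^{jd}$ vectors of the form $\sigma\eta$, with $0\le\sigma\le\sigma_j=c_12^{-j\alpha}$. We apply (2.9) to them with $\phi=f_{2jd}$ from Proposition 8.

Let $\varphi$ be the sum of all the resulting terms $V_0(\eta-\phi)$, those of level $j>J$ being multiplied by $\sigma_j$. All summands are nonnegative. Using continuity at the boundary of the cube, we get
$$\mathbf Y(\mathbf r)\le f^*+\varphi,\quad\mathbf r\in[0,1]^d,\qquad f^*=f+\sum_{j>J}\sigma_jf_{2jd}\ge0 .$$
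Put $\delta_J=\sum_{j>J}(1+3jd)\sigma_j$, which tends to $0$ as $J\to\infty$. Proposition 8 and the triangle inequality give
$$\|f^*\|\le\|f\|+\delta_J\sqrt D,\qquad(E\|\varphi\|^2)^{1/2}\le2^{Jd}\sqrt{D_X(f)}+\delta_J\sqrt D. \tag{2.10}$$

*Step 3: the large cube.* With $Q=[-\sqrt T,\sqrt T]^d$, define
$$\chi_T(\mathbf r)=\int_{[0,T]^d+Q}B_Y(\mathbf r-\mathbf r')\,d\mathbf r'\Big/\int_QB_Y(\mathbf r')\,d\mathbf r' .$$
Then $\chi_T\in\mathbf H_Y$, and
$$\chi_T\ge1\text{ on }[0,T]^d,\qquad\|\chi_T\|^2\le(1+o(1))T^d/\beta. \tag{2.11}$$

On $G\times[0,1]^d$ the function $\varphi\otimes\chi_1$ majorizes $Z-f^*$. By (2.4), on this set
$$\Psi_Z(f^*/s)\le C_s\|\chi_1\|^2E\|\varphi\|^2 .$$
For integer $T$, subadditivity extends this bound to $G\times[0,T]^d$ with an extra factor $T^d$. Since $f^*\otimes\chi_T\ge f^*$ there, Proposition 2(c) yields
$$\sqrt{\Psi_T}\le\frac{\|f^*\|\,\|\chi_T\|}{s\sqrt2}+\left(C_s\|\chi_1\|^2\,T^dE\|\varphi\|^2\right)^{1/2}.$$
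After substituting (2.10), the estimate extends to infinite $G$, because $\|f\|$, $D$ and $D_X(f)$ do not increase under restriction. We divide by $T^{d/2}$ and let $T\to\infty$. Choosing first $s$ close to 1 and then $J$ large, we obtain (2.8).

*Step 4: conclusion.* Statement (i) follows from (2.7), from (2.8) with $f=0$, and from $D\le2\Psi_X$. Under (2.6), the estimates (2.7) and (2.8) give $\theta(X;Y)\sim D/(2\beta)$. Finally, Theorem 1 and Proposition 2(c) give, for every $s<1$,
$$\sqrt{D/2}\le\sqrt{\Psi_X}\le\|f\|/(s\sqrt2)+\sqrt{C_sD_X(f)} .$$
Hence $\Psi_X\sim D/2$, and (ii) follows. ∎

## 3. Proofs of the propositions

**Proof of Proposition 3.** We rotate the first copy of the field towards the normalized difference of the two copies and follow the energy of its majorant. The gain in energy controls $p'(\omega)$, while the final energy is bounded by Hargé's inequality.

Put $\rho=-\cos\omega$. Let $q(x,x')$ be the joint density of $g$ and $-g\cos\omega-g'\sin\omega$, two standard vectors with correlation $\rho$. Thus $p(\omega)=\int_{K\times K}q$. In the variables $(x,x')$, the vector $g'$ is
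$$z=(\rho x-x')/\sin\omega,$$
and $q$ is proportional to $\exp(-(|x|^2+|z|^2)/2)$. Hence
$$\nabla_xq=(z\cot\omega-x)\,q,\qquad\nabla_{x'}q=zq/\sin\omega. \tag{3.1}$$

Let $\mathbf e(x)$ be the outer unit normal to $K$, defined almost everywhere on $\partial K$. Integrals over $\partial K$ are taken with respect to surface measure. Plackett's identity [19] states that $\partial_\rho q=\operatorname{div}_x\nabla_{x'}q$. Since $d\rho/d\omega=\sin\omega$, it follows from (3.1) and the divergence theorem that
$$p'(\omega)=\int_{\partial K\times K}\langle z,\mathbf e(x)\rangle\,q. \tag{3.2}$$
Because $0\in K$, we also have
$$I:=\int_{\partial K\times K}\langle x,\mathbf e(x)\rangle\,q\ge0 .$$

Write $V=V_{sb}$. For $0\le\tau\le\omega/2$, define
$$u_\tau=x\cos\tau+z\sin\tau=\frac{x\sin(\omega-\tau)-x'\sin\tau}{\sin\omega},\qquad R(\tau)=\int_{K\times K}|V(u_\tau)|^2\,q .$$
By (3.1),
$$q\,\partial_\tau u_\tau=\sin\tau\,\nabla_xq+\sin(\omega-\tau)\,\nabla_{x'}q .$$
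The second expression for $u_\tau$ shows that the Lipschitz vector field
$$(x,x')\mapsto\big(\sin\tau\,V(u_\tau),\ \sin(\omega-\tau)\,V(u_\tau)\big)$$
on $R^{2n}$ has zero divergence. We have $R'(\tau)=2\int_{K\times K}\langle V(u_\tau),\partial_\tau u_\tau\rangle\,q$, so the divergence theorem leaves only boundary terms:
$$R'(\tau)=2\sin\tau\int_{\partial K\times K}\langle V(u_\tau),\mathbf e(x)\rangle\,q+2\sin(\omega-\tau)\int_{K\times\partial K}\langle V(u_\tau),\mathbf e(x')\rangle\,q. \tag{3.3}$$

On each facet of $K$ we have $x(t)=b(t)$ and $\mathbf e(x)=v_t/|v_t|$ for some $t$. By (2.1), for every $u\in R^n$,
$$\langle V(u),\mathbf e(x)\rangle\ge\max\big(\langle u-sx,\mathbf e(x)\rangle,\ 0\big).$$
This is where the sign of the covariance is used. It shows that both terms of (3.3) are nonnegative, so $R$ is nondecreasing. Dropping the second term and using (3.2), we also get
$$R'(\tau)\ge2\sin\tau\,\left[(\cos\tau-s)I+p'(\omega)\sin\tau\right].$$
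We integrate over $[0,\tau_0]$ and use $R(0)\ge0$:
$$R(\omega/2)\ge R(\tau_0)\ge(1-\cos\tau_0)(1+\cos\tau_0-2s)\,I+(\tau_0-\sin\tau_0\cos\tau_0)\,p'(\omega). \tag{3.4}$$
The first term on the right is nonnegative, because $s\le\cos^2(\tau_0/2)$.

It remains to bound $R(\omega/2)$ from above. Without conditioning,
$$u_{\omega/2}=g\cos(\omega/2)+g'\sin(\omega/2)$$
is a standard Gaussian vector. The event $\{x\in K,\ x'\in K\}$ is a convex set of pairs $(g,g')$. Given this event, $u_{\omega/2}$ has mean zero, since it is proportional to $x-x'$ and $q$ is symmetric. Proposition 2(b) in $R^{2n}$, applied to the convex function $|V(u_{\omega/2})|^2$, gives
$$R(\omega/2)\le p(\omega)\,E|V(g)|^2=p(\omega)D_X(sb).$$
Together with (3.4), this proves (2.5). ∎

**Proof of Proposition 7.** Let $\chi\in\mathbf H_Y$. By the reproducing property,
$$\int\chi^2d\nu\le\|\chi\|\left(\iint B_Y(r,r')\chi(r)\chi(r')\,d\nu\,d\nu\right)^{1/2}\le\|\chi\|\left(\int\chi^2d\nu\right)^{1/2}.$$
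The last step uses $B_Y\ge0$, the inequality $2\chi(r)\chi(r')\le\chi^2(r)+\chi^2(r')$, and the condition on $\nu$. Thus $\int\chi^2d\nu\le\|\chi\|^2$.

Expanding in an orthonormal basis of $\mathbf H_X$, we obtain
$$\|\varphi\|^2\ge\int\|\varphi(\cdot,r)\|^2_{\mathbf H_X}\,\nu(dr),\qquad\varphi\in\mathbf H_X\otimes\mathbf H_Y .$$
If $\varphi$ majorizes $Z=X\otimes Y$, the integrand is at least $\operatorname{Cap}(Z(\cdot,r))$. Each $Z(\cdot,r)$ has the law of $X$, so taking expectations completes the proof. ∎

**Proof of Proposition 8.** We first recall a standard fact. If $\Phi:R^m\to R^n$ is 1-Lipschitz, $\xi$ is standard Gaussian in $R^m$, and $F$ is convex, then
$$EF(\Phi(\xi)-E\Phi(\xi))\le EF(g). \tag{3.5}$$
Indeed, let $\xi=w(1)$ for a Brownian motion $w$. Then
$$\Phi(\xi)-E\Phi(\xi)=\int_0^1A\,dw,\qquad A(r)=E[\Phi'(\xi)\mid w(r)],$$
and $AA^*\le\mathrm{Id}$. Add $\int_0^1(\mathrm{Id}-AA^*)^{1/2}d\tilde w$, where $\tilde w$ is an independent Brownian motion in $R^n$. The sum is standard Gaussian by Lévy's theorem, and the added term has mean zero given $w$. Jensen's inequality gives (3.5).

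Write $V=V_0$ and $D=D_X$. On $R^n$ we introduce a substitute for the pointwise maximum:
$$x\sqcup x'=x+V(x'-x).$$
By (2.1), $x\sqcup x'\ge\max(x,x')$. The derivative of this map is $(\mathrm{Id}-P,\ P)$, where $P=V'(x'-x)$ is almost everywhere an orthogonal projection. Hence $\sqcup$ is 1-Lipschitz from $R^{2n}$ to $R^n$.

Put $M_0=g$ and $M_{j+1}=M_j\sqcup M_j'$, where $M_j'$ is an independent copy of $M_j$. Then $M_j$ is a 1-Lipschitz function of $2^j$ independent copies $g_i$ of $g$, and $M_j\ge g_i$ for every $i$. The vector $(M_j'-M_j)/\sqrt2$ is centered, and is also a 1-Lipschitz function of a standard Gaussian vector. The function $F=|V|^2$ is convex and homogeneous of degree 2, so (3.5) gives
$$E|V(M_j'-M_j)|^2\le2D,\qquad E|V(M_j-EM_j)|^2\le D .$$
Since $EM_{j+1}-EM_j=EV(M_j'-M_j)$, the first inequality implies $|EM_j|\le j\sqrt{2D}$.

Define
$$\varphi=EM_j+V(M_j-EM_j),\qquad f_j=E\varphi .$$
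Then $\varphi\ge M_j\ge g_i$ for all $i$. Consequently
$$f_j\ge0,\qquad|f_j|\le(1+j\sqrt2)\sqrt D,\qquad E|\varphi-f_j|^2\le D .$$

Finally, the vector $\varphi_i=E[\varphi-f_j\mid g_i]$ majorizes $g_i-f_j$, so $E|\varphi_i|^2\ge D_X(f_j)$. The $\varphi_i$ are the projections of $\varphi-f_j$ onto the mutually orthogonal spaces of centered functions of $g_i$. Bessel's inequality yields $2^jD_X(f_j)\le D$. ∎

## 4. Exact asymptotics of the exponents: examples

### 4.1 Pursuit with many evaders

Consider $N$ pursuers and $M$ evaders that move as independent copies of $W_h$. Let $T^{-\theta_{M,N}+o(1)}$ be the probability that every evader is ahead of every pursuer throughout $[1,T]$. Then $\theta_{M,N}=\theta(X;Y_h)$ for
$$X(i,j)=\xi_i-\eta_j,\qquad i\le N,\ j\le M,$$
with independent standard Gaussian $\xi_i,\eta_j$. Here $B\ge0$ and $\Psi_X=\ln\binom{M+N}{M}$. By Theorem 5(i), $\theta_{M,N}$ has the order $\ln\binom{M+N}M$, uniformly in $M$ and $N$. Moreover,
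$$\theta_{M,N}\sim M\ln(N/M)/\beta_h\qquad\text{as }N/M\to\infty. \tag{4.1}$$
For $M=1$ this is the asymptotics found in [13, 16], which refined Kesten's estimate [12].

To check (2.6), take the constant function $f=a=\sqrt{2\ln(N/M)}$. Then $\|f\|^2\le Ma^2$ and
$$D_X(f)\le NE(\xi_1-a)_+^2+ME(-\eta_1)_+^2\le M .$$
Let $\mu$ give mass $1/M$ to each pair $(i,j)$ with $\xi_i>(1-\varepsilon)a$, and let $k$ be the number of such indices $i$. Then
$$E\mu(X)\ge(1-\varepsilon)aEk,\qquad B(\mu,\mu)=k+k^2/M,\qquad Ek/M\to\infty .$$
Since $\varepsilon$ is arbitrary, (2.2) gives $D_X\ge(1-o(1))Ma^2$. Theorem 5(ii) now gives (4.1). It also gives $\Psi_X/D_X\to1/2$, so the left constant in (1.1) is optimal.

### 4.2 The two-parameter fractional Brownian sheet

For $W=W_{h_1}\otimes\dots\otimes W_{h_d}$ and $Y=Y_{h_1}\otimes\dots\otimes Y_{h_d}$, put
$$\theta_W=\lim_{T\to\infty}\frac{-\ln P(W\le1\text{ on }[0,T]^d)}{\ln^dT},\qquad\theta_Y=\lim_{T\to\infty}\frac{-\ln P(Y\le0\text{ on }[0,T]^d)}{T^d}.$$
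By [17, Theorem 5], $\theta_W$ is the exponent of $Y$ on the simplex $\{\mathbf r\ge0:\sum h_ir_i\le\sum h_i\}$. By [17, (2.7)–(2.10)], the exponent of a region is proportional to its volume. Hence
$$\theta_W=\frac{(h_1+\dots+h_d)^d}{d!\,h_1\cdots h_d}\,\theta_Y. \tag{4.2}$$

Let $d=2$, fix $h_2$, and write $h=h_1$. Take for $X$ the process $Y_h$ on $[0,L]$. As $L\to\infty$, we have $\Psi_X/L\to1-h$ by [14, 15]. Also $\theta(X;Y_{h_2})/L\to\theta_Y$, by subadditivity in each variable. Theorem 5(i) shows that $\theta_W$ has the order $(1-h)/h$, uniformly in $0<h<1$. Moreover,
$$\theta_Y\to\frac1{\beta_{h_2}},\qquad\theta_W\sim\frac{h_2}{2h\beta_{h_2}}\qquad\text{as }h\to0. \tag{4.3}$$
The limit $1/\beta_{h_2}$ is the value obtained in [17, Section 4] for a discrete model with formal index $h=0$.

To prove (4.3), let the integer $L$ tend to infinity sufficiently fast as $h\to0$, and put $a=E\max_{[0,1]}Y_h$. For small $h$ the covariance
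$$B_h(r)=\tfrac12\left[e^{-hr}+e^{hr}\left(1-(1-e^{-r})^{2h}\right)\right],\qquad r\ge0,$$
is decreasing, and $B_h(e^{-1/h})$ stays away from 1. Sudakov's inequality gives $a^2\ge c/h$, while $\beta_h\sim1/h$.

Let $\mu$ put a unit mass at a maximum point of $Y_h$ in each interval $[i-1,i]$, $i\le L$. Then $B(\mu,\mu)\le L(\beta_h+3)$, and (2.2) gives
$$D_X\ge La^2/(\beta_h+3)\ge c'L .$$
Take $f=(a+\sqrt a)\chi_L$, with $\chi_L$ as in (2.11) for $Y_h$. Then $\|f\|^2\le(1+o(1))D_X$. Subadditivity and Gaussian concentration give
$$D_X(f)\le2\Psi_X(f)\le-2L\ln(1-e^{-a/2})=o(L).$$
Thus (2.6) holds, and (4.3) follows from Theorem 5(ii) and (4.2).

### 4.3 Sheets with many parameters

Let $h_1=\dots=h_d=h$ be fixed. We show that
$$\theta_W\sim\frac1{2h}\sqrt{\frac d{2\pi}}\left(\frac e{\beta_h}\right)^d\ln d\qquad\text{as }d\to\infty. \tag{4.4}$$
For the Brownian sheet $\beta_{1/2}=4$, so the exponent decreases geometrically in $d$. This example needs only the left half of (1.1). Put $a_0^2=h^{-1}d\ln d$. By (4.2) and Stirling's formula, it suffices to prove that $\theta_Y\sim a_0^2/(2\beta_h^d)$.

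For the lower bound, let $a=(1-\varepsilon)a_0$, $p=P(Y(\mathbf 0)>a)$ and $U=\{\mathbf r:B_Y(\mathbf r)>d^{-2}\}$. We have $\int B_h^\lambda\le C\lambda^{-1/(2h)}$ for $\lambda\ge1$. Taking $\lambda=d/\ln d$, we get
$$|U|\le d^{2\lambda}\int B_Y^\lambda\le e^{-(1+o(1))a_0^2/2}=o(p\beta_h^d).$$
Outside $U$ we have $a^2B_Y\to0$ uniformly, so Plackett's identity gives $P(Y(\mathbf 0)>a,\ Y(\mathbf r)>a)=(1+o(1))p^2$ there. For $\mu=1\{Y>a\}\,d\mathbf r$ on $[0,T]^d$, it follows that
$$E\mu(Y)\ge apT^d,\qquad EB_Y(\mu,\mu)\le T^d\left(p|U|+(1+o(1))p^2\beta_h^d\right).$$
By (2.2) and (1.1), $\theta_Y\ge(1-o(1))a^2/(2\beta_h^d)$.

For the upper bound, let $a=(1+\varepsilon)a_0$. Since
$$E|Y(\mathbf r)-Y(\mathbf r')|^2\le C\sum_i|r_i-r_i'|^{2h},$$
the Sudakov–Fernique inequality bounds the expected maximum of $Y$ on a cube of side $d^{-1/(2h)}$ by $C\sqrt d$. There are $e^{a_0^2/2}$ such cubes per unit volume. By concentration and subadditivity, the cost per unit volume of staying below $a$ is at most
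$$2\exp\left(a_0^2/2-(a-C\sqrt d)^2/2\right)=o(\beta_h^{-d}).$$
Proposition 2(c) with $f=a\chi_T$ gives $\theta_Y\le(1+o(1))a^2/(2\beta_h^d)$. This proves (4.4).

The value of $\theta_W$ for a fixed $d\ge2$ remains unknown. So does the best upper constant in (1.1). It lies between $\ln4$ and $5/2$, and we conjecture that it equals $\ln4$.
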